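\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.76,hscale=0.74]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbI}{\mathbb I}
\newcommand{\bbL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fC}{\mathfrak C}
\newcommand{\sM}{\mathsf M}
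\newcommand{\hM}{\widehat{\mathsf M}}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\red}{_{\mathrm{red}}}
\newcommand{\vir}{^{\mathrm{vir}}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\cHom}{\mathcal H\mathrm{om}}
\newcommand{\cExt}{\mathcal E\mathrm{xt}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Chow}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[Curve counting in positive characteristic]{The MNOP and Gopakumar--Vafa conjectures in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Gromov--Witten/stable pairs correspondence for smooth projective threefolds with nef anticanonical class in every positive characteristic.
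We also prove that their Gopakumar--Vafa invariants are integers and vanish in large genus.
No lifting to characteristic zero is assumed, so the results cover all projective Calabi--Yau threefolds.
Both theorems follow from a Lefschetz principle: on the Chow variety, the virtual classes of such a threefold are finite linear combinations of the invariants of complex local curves.
The method is non-archimedean.
We deform formal neighborhoods of curves in non-algebraic directions, and count curves in the deformed threefolds by means of derived Hom spaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$ and a smooth projective threefold $X$ over $k$.
Let $\beta\ne0$ be a numerical class of curves on $X$, put $\kappa\coloneqq c_1(X)\cdot\beta$, and write $\Ch_\beta(X)$ for the Chow variety of effective $1$-cycles of class $\beta$.
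Curves of class $\beta$ can be counted as stable maps or as stable pairs.
Pushing the virtual classes forward to the Chow variety gives two series
\[ Z_\GW(X,\beta)\in A_\kappa(\Ch_\beta(X))(\!(u)\!),\qquad Z_\PT(X,\beta)\in A_\kappa(\Ch_\beta(X))(\!(q)\!). \]
They determine all Gromov--Witten and Pandharipande--Thomas invariants with primary insertions.

Over $\C$, the conjecture of Maulik, Nekrasov, Okounkov and Pandharipande \cite{MNOP}, in the form given in \cite{PT}, predicts that the two sets of invariants agree after a change of variables.
Following work on local curves, toric threefolds and complete intersections \cite{BP,OP,MOOP,PP}, Pardon proved it for all complex threefolds with $-K_X$ nef \cite{Pardon}.
The integrality and finiteness conjectures of Gopakumar and Vafa \cite{GV} were proved over $\C$ by Ionel--Parker \cite{IP} and Doan--Ionel--Walpuski \cite{DIW}.
These three general theorems rest on perturbing a complex or almost complex structure.

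The invariants also make sense in characteristic $p$ (cf.\ \cite{AO,HT,Poma}).
There the complex theorems can be applied only through a lifting, and there are projective Calabi--Yau threefolds which do not lift to characteristic zero \cite{Hirokado,Schroer,CvS,BCCO}.
To our knowledge, even the rationality of $Z_\PT$ was open for Calabi--Yau threefolds in characteristic $p$.
We prove the conjectures with no hypothesis on liftings or on $p$.

\begin{thm}[MNOP correspondence, cf.\ Theorem \ref{thm:MNOP}] \label{thm:intro_MNOP}
Suppose that $-K_X$ is nef.
Then $Z_\PT(X,\beta)$ is the expansion of an element of $A_\kappa(\Ch_\beta(X))\otimes\Q(q)$, and under the substitution $-q=e^{iu}$ we have
\[ (-q)^{-\kappa/2}Z_\PT(X,\beta)=(-iu)^\kappa Z_\GW(X,\beta). \]
\end{thm}

For classes with $c_1(X)\cdot\beta=0$, the Gopakumar--Vafa invariants $n_{g,\beta}\in\Q$ are defined from the connected Gromov--Witten invariants $N_{g,\beta}$ by
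\begin{equation} \label{eq:GV}
\sum_{\beta,\,g\ge0}N_{g,\beta}\,u^{2g-2}v^\beta=\sum_{\beta,\,g\ge0}n_{g,\beta}\sum_{r\ge1}\frac1r\Big(2\sin\frac{ru}2\Big)^{2g-2}v^{r\beta}.
\end{equation}

\begin{thm}[Gopakumar--Vafa conjecture, cf.\ Theorem \ref{thm:GV}] \label{thm:intro_GV}
Suppose that $-K_X$ is nef and $c_1(X)\cdot\beta=0$.
Then $n_{g,\beta}\in\Z$ for all $g$, and $n_{g,\beta}=0$ for $g\gg0$.
\end{thm}

We deduce both from a statement that treats all the moduli spaces at once.
A \emph{counting problem} $\sM$ is a finite product of moduli problems of stable maps and stable pairs, each factor carrying a multiplicity.
A \emph{type} $\tau$ specifies a disjoint union of complex local curves and a curve class on it, and $N_\tau(\sM)\in\Q$ is the corresponding equivariant invariant.

\begin{thm}[Lefschetz principle, cf.\ Theorem \ref{thm:Lefschetz}] \label{thm:intro_Lefschetz}
Suppose that $-K_X$ is nef.
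There are finitely many types $\tau$ of Chern number $\kappa$ and classes $\gamma_\tau\in A_\kappa(\Ch_\beta(X))$ such that, for every counting problem $\sM$,
\[ \cyc_*[\sM(X,\beta)]\vir=\sum_\tau N_\tau(\sM)\,\gamma_\tau . \]
\end{thm}

Our starting point is the work of Porta and Yu \cite{PY,PYGW}, who introduced derived Hom spaces in rigid analytic geometry in order to count curves on non-archimedean spaces that need not be algebraic.
We use such counts to study algebraic varieties.
Although $X$ may have no deformations at all, the formal neighborhood of a curve in $X$ has many.
Their generic fibers are rigid analytic threefolds, in which curves move in families of the expected dimension.
We work throughout with formal models, and take from \cite{PY} the description of the cotangent complex of a Hom space.

The outline of the proof is due to Ionel--Parker and Pardon: achieve transversality, then argue by induction on multiplicities.
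From Pardon we also take the idea of deforming only a neighborhood of a curve, in a way that depends on the curve.
His argument uses analytic cycle spaces, bump functions on a real base, and generic transversality in complex geometry.
We replace them as follows.
Intersections with divisors map all the moduli spaces to one affine formal scheme $\Spf R$ (Section \ref{sec:sliced}).
The moduli spaces and their virtual classes algebraize over $\Spec R$, although the threefolds do not, and the whole situation can be localized at a non-closed point of $\Spec R$ (Sections \ref{sec:algebraization} and \ref{sec:virtual}).
Transversality comes from the smoothness of a map to the stack of all curves, so the failure of Sard's theorem does no harm (Section \ref{sec:transversality}).
The induction is carried out in Section \ref{sec:smooth}; local curves are the only threefolds that we ever lift.
The three theorems are deduced in Section \ref{sec:main}.
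As in \cite{Pardon}, the nefness hypothesis is essential to the dimension count, and we do not treat descendent insertions.

\bigskip
\paragraph{\textbf{Notations and terminology}}
Chow groups have rational coefficients.
For a regular ring $R$ and a closed subset $Z\subset\Spec R$, we write $A^c_Z(R)$ for the Chow group of cycles on $Z$ having codimension $c$ in $\Spec R$.
We use intersection theory over a regular base as in \cite[\S20.1]{Fulton} and \cite[\S6]{EG}.
Formal schemes are noetherian and separated, and their morphisms need not be adic.
The projective bundle $\bbP(V)$ parametrizes lines in $V$.
Complexes are indexed cohomologically.

\section{Review of curve counting} \label{sec:review}

This section fixes our conventions on virtual classes and recalls the theory of local curves.

Let $\cX$ be a projective scheme over a noetherian scheme $S$.
Let $M_g(\cX/S)$ be the stack of nonconstant stable maps from connected unmarked curves of genus $g$.
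Let $P_n(\cX/S)$ be the space of stable pairs $\cO\to F$, where $F\ne0$ is pure of dimension one, the cokernel is finite, and $\chi(F)=n$.
In each degree, the first is a proper Artin stack with finite stabilizers and projective coarse space \cite{AO}, and the second is a proper algebraic space \cite[Chapter 9]{Kollar}.
For quasi-projective $\cX$ we use the evident open substacks.
Each geometric point has an associated effective $1$-cycle.

Now let $\cX/S$ be smooth of relative dimension three, with tangent bundle $T$.
We write $c_1$ for $c_1(T)$.

\begin{defin}
A \emph{counting problem} is a nonempty finite list $\sM=((M^i,a_i))_i$, where each $M^i$ is one of the symbols $M_g$, $P_n$, and $a_i\ge1$ is an integer.
We let $\sM(\cX/S)$ be the open and closed substack of the fiber product of the $M^i(\cX/S)$ on which the cycle $z_i$ of the $i$-th factor satisfies $(a_i-1)\,c_1\cdot z_i=0$ for all $i$.
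The \emph{cycle} of a point of $\sM(\cX/S)$ is $z=\sum a_iz_i$.
We denote the set of counting problems by $\Lambda$.
\end{defin}

The same definition applies to any projective scheme equipped with a vector bundle $T$.

Let $\fC$ be the product of the smooth stacks of prestable curves, one for each factor $M_g$.
The morphism $\sM(\cX/S)\to\fC\times S$ is representable.
It has a perfect obstruction theory $E$, the sum over the factors of
\begin{equation} \label{eq:E}
(R\pi_*f^*T)^\vee\qquad\text{or}\qquad\big(R\pi_*R\cHom(\bbI,\bbI)_0[1]\big)^\vee ,
\end{equation}
where $f$ is the universal map and $\bbI=[\cO\to F]$ the universal complex \cite{BF,PT,HT}.
Its construction is recalled in Lemma \ref{lem:obstruction}.
For regular $S$ we obtain a virtual class of relative dimension $c_1\cdot z$.
It depends only on the class of $E$ in $K$-theory \cite{Siebert}.

We use two standard properties of the virtual class of an obstruction theory relative to $\fC\times S$ (cf.\ \cite[\S7]{BF}, \cite{Manolache}).
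Their proofs involve only normal cones and Gysin maps, and apply over any regular base.
\begin{enumerate}[(V1)]
\item It commutes with pullback along a morphism $S'\to S$ of regular schemes which is flat or a closed immersion.
\item If $S\to S_0$ is smooth, compatible obstruction theories relative to $\fC\times S$ and to $\fC\times S_0$ give the same class.
\end{enumerate}

Inseparable maps may have non-reduced automorphism groups.
To push a class forward from a proper moduli stack, we therefore pull it back to a finite flat cover by an algebraic space (Lemma \ref{lem:cover}), divide by the degree, and push forward from the cover.
Taking the fiber product of two covers shows that the result does not depend on the cover.
This operation commutes with flat pullbacks and Gysin maps.

For $X$ and $\beta$ as in the introduction, let $\sM(X,\beta)$ be the locus where the cycle has class $\beta$.
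We set
\begin{equation} \label{eq:series}
\begin{aligned}
Z_\GW(X,\beta)&\coloneqq\sum_{r\ge1}\frac1{r!}\sum_{g_1,\dots,g_r}\cyc_*[(M_{g_1}\times\dots\times M_{g_r})(X,\beta)]\vir\,u^{\sum(2g_i-2)},\\
Z_\PT(X,\beta)&\coloneqq\sum_n\cyc_*[P_n(X,\beta)]\vir\,q^n ,
\end{aligned}
\end{equation}
where all multiplicities $a_i$ equal $1$.

\begin{defin}
A \emph{type} is a nonempty finite list $\tau=((g_i,\kappa_i,m_i))_i$ of integers with $g_i\ge0$, $\kappa_i\ge0$, $m_i\ge1$ and $(m_i-1)\kappa_i=0$.
Its \emph{Chern number} is $\sum\kappa_i$, and its \emph{size} is $\sum m_i^2$.
A \emph{local curve of type $\tau$} is a disjoint union $Y$ of total spaces of bundles $L_{i1}\oplus L_{i2}$ over smooth connected projective curves $C_i$ of genus $g_i$, such that $c_1(Y)\cdot C_i=\kappa_i$ and $\deg L_{i1}-\deg L_{i2}\in\{0,1\}$.
\end{defin}

Let $Y$ be a complex local curve of type $\tau$.
The torus $\mathbb G_m^2$ scales the two summands, with equivariant parameters $t_1,t_2$.
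Let $\Res_\tau(\sM)$ be the integral of $1$ over the virtual class of $\sM(Y,\sum m_i[C_i])$, defined by localization \cite{GP}.
It is a Laurent polynomial in $t_1,t_2$, as formula \eqref{eq:residue} will show.
Put
\[ N_\tau(\sM)\coloneqq\Res_\tau(\sM)\big|_{(t_1,t_2)=(1,-1)} . \]
Thus $N_\tau$ is an element of the vector space $\Q^\Lambda$ of functions on $\Lambda$.
Define $Z_\GW(\tau)$ and $Z_\PT(\tau)$ as in \eqref{eq:series}, using $N_\tau$.

\begin{thm}[Bryan--Pandharipande, Okounkov--Pandharipande] \label{thm:local_curves}
\leavevmode
\begin{enumerate}
\item If $\tau$ has Chern number $\kappa$, then $Z_\PT(\tau)\in\Q(q)$, and $(-q)^{-\kappa/2}Z_\PT(\tau)=(-iu)^\kappa Z_\GW(\tau)$ under $-q=e^{iu}$.
\item For the type consisting of one triple $(g,0,m)$,
\[ Z_\GW(g,0,m)=\sum_{\lambda\vdash m}\ \prod_{\square\in\lambda}\Big(2\sin\frac{h(\square)u}2\Big)^{2g-2}, \]
where $h(\square)$ is the hook length.
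For $g=0$ this gives
\[ 1+\sum_{m\ge1} Z_\GW(0,0,m)v^m=\exp\sum_{r\ge1}\frac{v^r}r\Big(2\sin\frac{ru}2\Big)^{-2}. \]
\end{enumerate}
\end{thm}

Part (2) is the anti-diagonal formula of \cite[\S7]{BP}.
In (1), both sides are multiplicative in the components, and the connected case follows from \cite{BP}, \cite{OP} and \cite[\S5]{MPT}; see also \cite{Monavari}.
The identity there is over $\Q(t_1,t_2)$.
To specialize it, clear denominators by a polynomial in $q,t_1,t_2$ which is not divisible by $t_1+t_2$.

From now on $\kappa$ is fixed, and
\[ U\subset\Q^\Lambda \]
denotes the linear span of the $N_\tau$ for the types of Chern number $\kappa$.
For a vector space $V$, we regard $V\otimes U$ as a space of functions $\Lambda\to V$.

\section{Sliced families} \label{sec:sliced}

Here we introduce the formal threefolds in which curves will be counted, together with a substitute for their Chow varieties.

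A \emph{base ring} is a regular $F$-finite $\overline{\mathbb F}_p$-algebra $A$, complete with respect to an ideal $I$, which may be zero.
Such rings are excellent.
We put $B\coloneqq\Spf A$.

\begin{defin} \label{def:sliced}
A \emph{sliced family} over $A$ consists of:
\begin{enumerate}[(i)]
\item a formal scheme $\fX$, formally smooth of relative dimension three over $B$, such that $\fX\red\to B\red$ is proper with fibers of dimension at most one;
\item finitely many relative effective Cartier divisors $D_j\subset\fX$, the \emph{slices}, such that $(D_j)\red$ is finite over $B\red$ and every irreducible curve in a fiber of $\fX\red$ meets some $D_j$;
\item $B$-morphisms $\varphi_j\colon D_j\to\bbP(V_j)$, where $V_j$ is a finite projective $A$-module;
\item integers $n_j\ge0$, and a section $o$ over $\Spec A$ of $\Pi\coloneqq\prod_j\bbP(\Sym^{pn_j}V_j)$.
\end{enumerate}
\end{defin}

Let $\cI$ be the largest ideal of definition of $\fX$, and put $\fX_m\coloneqq V(\cI^m)$ and $\nu\coloneqq\sum n_j$.
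The line bundle $\cO(\sum D_j)$ is ample on $\fX_m$, so $\fX_m$ is projective over $A$.
We consider only objects whose cycle $z$ satisfies $z\cdot D_j=n_j$ for all $j$ and $c_1\cdot z=\kappa$.
With this convention, put $\sM(\fX/B)\coloneqq\colim_m\sM(\fX_m/A)$.

We will use the following observation twice.
If $C$ is a closed subscheme of a fiber $\fX_b$ whose cycle has degree at most $\nu$ on $\sum D_j$, then $\cI^\nu\cO_C$ has finite support.
Hence, for every vector bundle $G$ on $\fX$,
\begin{equation} \label{eq:H1}
H^1(C,G|_C)\ \text{ is a quotient of }\ H^1(\fX_{\nu,b},G).
\end{equation}

\begin{lem}
The functor $\sM(\fX/B)$ is a noetherian formal algebraic stack, whose reduction is proper over $B\red$.
\end{lem}

\begin{proof}
It suffices to treat one factor.
Write $M^{(m)}$ for its moduli stack on $\fX_m$, and $F$ for the universal sheaf or the structure sheaf of the universal curve.
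At a geometric point, $F$ is killed by $\cI^\nu$.
For a stable map this holds because the source is reduced, and for a stable pair because $F$ is pure of generic length at most $\nu$.
So $M^{(\nu)}\subset M^{(m)}$ is defined by a nilpotent ideal $\mathfrak j$.
From $\cI^\nu F\subset\mathfrak jF$ we get $\cI^{l\nu}F\subset\mathfrak j^lF$, that is, $V(\mathfrak j^l)\subset M^{(l\nu)}$.
Therefore $V(\mathfrak j^l)$ does not depend on $m\ge l\nu$.
These stacks form an adic system with the same colimit as the $M^{(m)}$, and \cite[$0_{\mathrm I}$, 7.2.7--7.2.8]{EGA} applies.
\end{proof}

For a cycle $z$ in a geometric fiber, write $\varphi_{j*}(z\cdot D_j)=[v_1]+\dots+[v_{n_j}]$.
Let $w(z)\in\Pi$ be the point with $j$-th coordinate $[(v_1\cdots v_{n_j})^p]$.
The $p$-th power will be useful in Lemma \ref{lem:obstruction}.

\begin{lem} \label{lem:w}
There is a morphism $w\colon\sM(\fX/B)\to\Pi$, compatible with base change, whose value at a geometric point with cycle $z$ is $w(z)$.
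It factors through the $p$-th power map $\prod_j\bbP(\Sym^{n_j}V_j)\to\Pi$.
\end{lem}

\begin{proof}
Since forms can be multiplied, we may consider one factor and one slice $D$.
For a family over a noetherian scheme $S$, let $\cK$ be $Rf_*\cO_C$ or $F$.
Then $R\varphi_*(\cK\otimes^L\cO_D)$ is a perfect complex on $\bbP(V)_S$ with support finite over $S$.
Transport it to $\bbP(V^\vee)_S$ by the incidence correspondence.
The result is generically acyclic on each fiber, so \cite{KM} attaches to it a relative Cartier divisor, compatibly with base change.
On a geometric fiber this is the divisor of $v_1\cdots v_n$.
It remains to see that the divisor is effective.

This can be checked when $S$ is artinian local with algebraically closed residue field, one point $y$ of the support at a time.
Let $x$ be an equation of $D$ at $y$.
Write $\varphi=[1:\varphi_1:\dots:\varphi_N]$ near $y$, and lift the $\varphi_i$ to the completed local ring of $\fX_S$.
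The contribution of $y$ is the divisor of $\det(\lambda_0+\sum\lambda_i\varphi_i)$, computed on the derived reduction of $\widehat\cK_y$ modulo $x$.
Now $\widehat\cK_y$ is perfect over $\cO_S[\![x]\!]$, and becomes a free module over $\cO_S(\!(x)\!)$, of rank $n_y$ say.
Hence
\[ \det\big(1+\textstyle\sum\lambda_i\varphi_i\mid\widehat\cK_y\big)\in\cO_S[\![x]\!][\![\lambda_1,\dots,\lambda_N]\!] \]
is a polynomial in $\lambda$ of degree at most $n_y$.
Setting $x=0$ and homogenizing proves effectivity.
\end{proof}

The construction applies equally to flat families of one-dimensional subschemes.
It also applies, in any characteristic, to a smooth algebraic family with divisors containing no component of the curves considered.

Let $R$ be the ring of functions on the completion of $\Pi$ along $o$.
It is a base ring for the ideal $I_R$ generated by $I$ and the ideal of $o$.
We have $R/I_R=A/I$, and $R$ depends only on $o$ modulo $I$.
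Put
\[ \hM\coloneqq\sM(\fX/B)\times_\Pi\Spf R . \]

\begin{defin}
A sliced family is \emph{isolated} if $\hM\to\Spf R$ is adic for every $\sM\in\Lambda$.
Equivalently, the locus $\{w=o\}$ in $\sM(\fX/B)\times_BB\red$ is an algebraic stack of finite type over $B\red$, and not merely a formal one.
\end{defin}

This condition depends only on the restriction of the family to $B\red$.
It is preserved by base change and by adding slices.

\section{Algebraization} \label{sec:algebraization}

Fix an isolated family.
Our aim in this section is to algebraize the stacks $\hM$, and to show that near any point of $\Spec R$ they come from another isolated family.
Write $\fX_R\coloneqq\fX\times_B\Spf R$.

\begin{lem} \label{lem:Gamma}
For each $\sM$ there is a closed formal subscheme $\Gamma\subset\fX_R$, adic over $\Spf R$ and containing $(\fX_R)\red$, through which the universal object over $\hM$ factors.
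\end{lem}

\begin{proof}
Let $\cC\to\hM$ be the disjoint union of the universal curves and of the schematic supports of the universal sheaves.
It is adic and proper over $\Spf R$, so $h\colon\cC\to\fX_R$ is adic and proper.
By the coherence theorem for proper stacks \cite{Olsson}, the graded module $\bigoplus_lR^ih_*(I_R^l\cO_\cC/I_R^{l+1}\cO_\cC)$ is finitely generated over $\bigoplus_lI_R^l\cO_{\fX_R}$ for each $i$.
As in \cite[III, 3.4.2--3.4.4]{EGA}, it follows that $h_*\cO_\cC$ is coherent and that its topology is $I_R$-adic.
Its schematic support is therefore adic over $\Spf R$.
Let $\Gamma$ be the union of this support with $(\fX_R)\red$.
\end{proof}

Let $\Gamma_l$ be the $l$-th infinitesimal neighborhood of $\Gamma$ in $\fX_R$.
It is adic and proper over $\Spf R$, with an ample line bundle.
By Grothendieck's existence theorem it is the completion of a projective $R$-scheme with fibers of dimension at most one, which we denote by the same letter.
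The restrictions of $T$, $D_j$ and $\varphi_j$ algebraize as well.
Let $\fY\coloneqq\colim_l\Gamma_l$ be the colimit of these \emph{schemes}, and let $o_R$ be the tautological section of $\Pi\otimes_AR$ over $\Spec R$.

\begin{lem} \label{lem:Y}
With these data, $\fY$ is a sliced family over the ring $R$ equipped with the zero ideal.
Its $I_R$-adic completion is $\fX_R$.
\end{lem}

\begin{proof}
The $\Gamma_l$ form an adic system, so $\fY$ is a noetherian formal scheme.
The ideal of $\Gamma$ and $I_R$ generate an ideal of definition of $\fX_R$, which gives the second assertion.
Thus the conditions of Definition \ref{def:sliced} hold at the points over $V(I_R)$.
They are stable under generization; for formal smoothness this follows from the Jacobian criterion.
Since $\Gamma$ is proper over $R$, every point of $\fY$ specializes to a point over $V(I_R)$.
\end{proof}

By Lemma \ref{lem:w}, applied to $\fY$, the morphism $w$ is defined on the proper $R$-stack $\sM(\Gamma/R)$.
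We put
\[ \bM\coloneqq\{w=o_R\}\subset\sM(\Gamma/R). \]
Its completion is $\hM$.
A closed substack of a proper $R$-stack is determined by its completion, so $\bM$ does not change when $\Gamma$ is enlarged.
For the same reason, a continuous change of base ring, inducing $R\to R'$, replaces $\bM$ by $\bM\otimes_RR'$.

Let $Z\subset\Spec R$ be the union of the images of all the stacks $\bM$.
A \emph{cycle over} a point $\eta\in Z$ is the cycle of a point of some $\bM$ lying over $\eta$, with values in an algebraic closure of the residue field.

\begin{lem} \label{lem:uniform}
The set $Z$ is closed.
One can choose a single $\Gamma$ such that, for every $\sM$, some $\Gamma_l$ has the property of Lemma \ref{lem:Gamma}.
For this choice $\fY$ is isolated.
There are finitely many cycles over each point of $Z$.
\end{lem}

\begin{proof}
Let $\sum m_iC_i$ be the cycle of a geometric point of some $\bM$, so that $\sum m_i\le\nu$.
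Specialize $C_i$ in the Hilbert scheme to a point over $V(I_R)$.
By semicontinuity and \eqref{eq:H1}, the geometric genus of $C_i$ is bounded by the number of generators of the $A$-module $H^1(\fX_\nu,\cO)$.
Taking $m_i$ copies of the normalization of each $C_i$, we realize the same cycle, over the same point of $\Spec R$, by one of a fixed finite set of counting problems.
Hence $Z$ is closed.

Choose $\Gamma$ for this finite set.
It contains the support of every cycle, which gives the second and the last assertions.
The locus $\{w=o_R\}$ in $\sM(\Gamma_l/R)$ equals $\bM$ for all large $l$, so $\fY$ is isolated.
\end{proof}

We keep this $\Gamma$ from now on.
Cycles over points outside $V(I_R)$ live on rigid analytic fibers of $\fX$.
The next proposition makes them visible on a closed fiber.

\begin{prop} \label{prop:localization}
Let $\eta\in Z$, and let $L$ be an algebraic closure of its residue field.
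There is an isolated family $\fX^\sharp$ over a power series ring $L[\![b]\!]$ in finitely many variables, with $\fX^\sharp\red=(\Gamma_L)\red$, and a flat homomorphism $\theta\colon R\to R^\sharp$ to its associated ring, with the following properties.
The closed point of $\Spec R^\sharp$ maps to $\eta$, and for every $\sM$ the stack attached to $\fX^\sharp$ is $\bM\otimes_{R,\theta}R^\sharp$.
\end{prop}

\begin{proof}
By Cohen's theorem, there is a flat local homomorphism $R_\eta\to L[\![b]\!]$ inducing the given extension of residue fields.
Consider three isolated families:
\begin{enumerate}[(a)]
\item the base change $\fX_R$ of $\fX$, over $(R,I_R)$;
\item the family $\fY$, over $(R,0)$;
\item the base change $\fX^\sharp$ of $\fY$ to $L[\![b]\!]$, with its maximal ideal.
\end{enumerate}
In (a) we may use $o_R$ in place of $o$, since they agree modulo $I_R$.
Then (a) and (b) have the same associated ring $R_1$, with two different adic topologies, and (a) is the completion of (b).
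So they give the same proper stacks over $R_1$.

In case (a) we have $\Spf R_1=\Spf R\times_B\Spf R$, where the first factor is the base and the second records the value of $w$.
By base change, the stacks in question are $\bM\otimes_RR_1$, formed along the second projection.
This projection is flat.
The passage from (b) to (c) is a base change, and $R_1\to R^\sharp$ is flat because $R\to L[\![b]\!]$ is.
Let $\theta$ be the composite.
The closed point of $\Spec R^\sharp$ maps to the point $\eta$ of the diagonal, and hence to $\eta$.
\end{proof}

\section{Virtual classes} \label{sec:virtual}

We next construct virtual classes on the stacks $\bM$ and establish their functoriality.

\begin{lem} \label{lem:obstruction}
Let $E$ be the complex on $\hM$ given by \eqref{eq:E}.
Then $E\oplus w^*\Omega_{\Pi/A}[1]$ is the completion of a canonical perfect obstruction theory for $\bM$ over $\fC\times\Spec R$.
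It is compatible with base change, and with the identification in Proposition \ref{prop:localization}.
\end{lem}

\begin{proof}
The derived formal completion of a noetherian scheme is the colimit of the usual infinitesimal neighborhoods \cite[\S6.8]{GR}.
So we may regard $\hM$ as a functor on derived rings, and $\bbL_{\hM/\fC\times\Pi}$ is the completion of $\bbL_{\bM/\fC\times\Spec R}$.
We first construct an obstruction theory $E\to\bbL_{\hM/\fC\times B}$.
By the criterion of \cite[Theorem 4.5]{BF}, it suffices to map each factor to an infinitesimally cartesian derived functor which has the cotangent complex \eqref{eq:E} along the image, and which has the same deformations over discrete artinian rings.

For stable maps we take the derived Hom space from the universal prestable curve to $\fX$.
The cotangent complex of $\fX/B$ is the vector bundle $T^\vee$.
As in \cite[Lemma 8.4]{PY}, derivations at $f$ with values in a module $G$ are maps $f^*T^\vee\to\pi^*G$, or equivalently maps from $\pi_+f^*T^\vee=(R\pi_*f^*T)^\vee$ to $G$.
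This complex has amplitude $[-1,0]$.

For stable pairs we take the functor sending $S$ to the space of perfect complexes on $\fX_S$ with trivialized determinant.
At the complex $\bbI$ of a family of stable pairs, derivations are computed by $R\Gamma(\fX_S,R\cHom(\bbI,\bbI)_0\otimes G)[1]$.
The perfect complex $R\cHom(\bbI,\bbI)_0$ has cohomology supported on a subscheme proper over $S$.
So its pushforward is perfect, and we obtain the cotangent complex \eqref{eq:E}.
On a geometric fiber, $R\cHom(\bbI,\bbI)_0$ is self-dual, has support of dimension one, and has no cohomology sheaves in degrees $\le0$ \cite[\S1]{PT}.
By duality, its cohomology sheaves lie in degrees $1$ and $2$, and the latter has finite support.
Hence $E$ has amplitude $[-1,0]$.

We check that deformations of the complex come from pairs, as in \cite[\S2]{PT}.
Let $S$ be artinian local, and let $\bbI$ be a deformation with trivialized determinant of $\bbI_0=[\cO\to F_0]$.
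Work on the spectrum of the ring of an affine open of $\fX_S$.
Let $W$ be the support of $F_0$, and $W'$ the support of the cokernel of $\cO\to F_0$; they have codimensions two and three.
Away from $W'$ the complex $\bbI$ is a flat sheaf, and away from $W$ the determinant identifies it with $\cO$.
The resulting map $\bbI\to\cO$ extends uniquely over $W\smallsetminus W'$, because $\cO$ has depth at least two there.
Next, consider the triangle
\[ \cO\longrightarrow\bbI_0^\vee\longrightarrow\cExt^2(F_0,\cO)[-1]. \]
The sheaf on the right is pure, so $H^i_{W'}(\bbI_0^\vee)=0$ for $i\le1$.
The same holds for $\bbI^\vee$ by induction on the length of $S$.
Hence $\bbI\to\cO$ extends uniquely over $W'$, and the local extensions glue.
The cone restricts to $F_0$ on the closed fiber, so it is a flat sheaf.
This gives the required unique deformation of the pair.

The $p$-th power map in Lemma \ref{lem:w} has zero differential.
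Therefore there is a canonical splitting
\[ \bbL_{\hM/\fC\times\Pi}\simeq\bbL_{\hM/\fC\times B}\oplus w^*\Omega_{\Pi/A}[1], \]
and $E\oplus w^*\Omega_{\Pi/A}[1]$ is a perfect obstruction theory relative to $\fC\times\Pi$.
Finally, for a proper Artin stack over a complete noetherian ring, completion is an equivalence on pseudo-coherent complexes \cite{Olsson,HLP}, and it detects connectivity and amplitude.
So the obstruction theory algebraizes uniquely.
Every step commutes with base change and completion, which gives the compatibilities.
\end{proof}

By Lemmas \ref{lem:cover} and \ref{lem:projective}, $\bM$ is the quotient of a quasi-projective $R$-scheme by a linearized action, and it has a finite flat cover by a projective $R$-scheme.
So the constructions of Section \ref{sec:review} apply.

\begin{defin}
Put $c\coloneqq\dim(\Pi/A)-\kappa$.
We denote by $\cl\sM\in A^c_Z(R)$ the pushforward of $[\bM]\vir$, and by $\cl-$ the function $\sM\mapsto\cl\sM$ on $\Lambda$.
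\end{defin}

Suppose that $z$ is a family of cycles over $B\red$ such that the objects with cycle $z$ form an open and closed subset of every $\hM$.
We then write $\bM_z$ for the corresponding part of $\bM$, and define $Z_z$ and $\cl\sM_z\in A^c_{Z_z}(R)$ accordingly.
The points of $\bM_z$ are those whose cycle specializes to $z$, so $Z_z$ is closed by the proof of Lemma \ref{lem:uniform}.
These objects do not change when $\fX$ is completed along the support of $z$.
When $B\red$ is the spectrum of an algebraically closed field, this applies to each of the finitely many cycles over the closed point, and $\cl\sM=\sum_z\cl\sM_z$.

\begin{lem} \label{lem:functoriality}
The following hold for the classes $\cl\sM$, and for their open and closed parts.
\begin{enumerate}
\item They commute with pullback along a change of base ring for which $R\to R'$ is flat or surjective, and along the map $\theta$ of Proposition \ref{prop:localization}.
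\item Let $A=k[\![b]\!]$, and let $z$ be a cycle over the closed point.
Add further slices, and extend $o$ so that its value at the closed point is still $w(z)$.
Let $R'$ be the new ring.
Then $Z'_z\to Z_z$ is finite, and $\cl\sM_z$ is the pushforward of $\cl\sM'_z$.
\item Let $I=0$, and suppose that the family is the completion of a smooth quasi-projective $\cX/A$ with algebraic slices, along a closed subset containing the supports of all cycles with $w=o$.
Then $o^!\cl\sM$ is the pushforward of $o^![\sM(\cX/A)]\vir$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (V1) and Lemma \ref{lem:obstruction}.

In (2) we have $R'=R[\![t]\!]$ for finitely many variables $t$.
These functions on $\hM_z$ algebraize to elements of the radical of the finite $R$-algebra $H^0(\bM_z,\cO)$.
Hence $\bM_z=\bM_z\otimes_{R[t]}R[\![t]\!]=\bM'_z$.
The two virtual classes agree, by (V2) for $R\to R[t]$ and (V1) for $R[t]\to R[\![t]\!]$.

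In (3), use (V2) to compute $[\sM(\cX/A)]\vir$ relative to $\fC\times\Pi$.
By (V1), both sides are then the pushforward of the virtual class of $\{w=o\}$ for the obstruction theory $E\oplus w^*\Omega_{\Pi/A}[1]$.
\end{proof}

\begin{lem} \label{lem:multiplicity}
Let $\eta$ be a generic point of $Z$ of codimension $c$, and let $\fX^\sharp$ be as in Proposition \ref{prop:localization}.
Suppose that for every cycle $z'$ over $\eta$, the function $\cl-^\sharp_{z'}$ lies in $A^c_{Z^\sharp_{z'}}(R^\sharp)\otimes U$.
Then the coefficient of $\eta$ in $\cl-$ lies in $U$.
The same holds for $\cl-_z$, and then only the cycles $z'$ specializing to $z$ need be considered.
\end{lem}

\begin{proof}
The set $Z^\sharp$ is the fiber of $\Spec R^\sharp\to\Spec R$ over $\eta$.
By flatness it is nonempty of pure codimension $c$.
By Lemma \ref{lem:functoriality}(1), the sum $\sum_{z'}\cl\sM^\sharp_{z'}$ equals the coefficient of $\eta$ times the fundamental cycle of this fiber, which is nonzero in $A^c_{Z^\sharp}(R^\sharp)$.
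\end{proof}

\section{Transversality} \label{sec:transversality}

The purpose of this section is to show that, after enlarging the base, $Z$ has at most the expected dimension and the relevant cycles have smooth support.
Here and in the next section, $k$ is an arbitrary algebraically closed field of characteristic $p$.

\begin{defin}
An isolated family is \emph{admissible} if $A$ is formally smooth over $k$, the scheme $B\red$ is connected and of finite type over $k$, and $c_1\cdot C\ge0$ for every irreducible curve $C$ in a closed fiber of $\fX\red$.

An admissible family is \emph{regular} if the Kodaira--Spencer map
\[ T_bB\longrightarrow H^1(C,T|_C) \]
is surjective for every closed point $b\in B$ and every closed subscheme $C\subset\fX_b$ whose $1$-cycle is bounded above by a cycle over $b$.
\end{defin}

For an admissible family, $A$ and $R$ are regular domains, in each of which all maximal ideals have the same height.
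Codimension $c$ in $\Spec R$ thus means dimension $\dim A+\kappa$.
Every curve in a fiber of $\Gamma$ specializes to an effective cycle in a closed fiber, and so has $c_1\ge0$.
In particular the families $\fX^\sharp$ are admissible over $L$.

\begin{lem} \label{lem:deformation}
\leavevmode
\begin{enumerate}
\item Every admissible family over $A$ is the restriction to $\epsilon=0$ of a regular family over some $A[\![\epsilon_1,\dots,\epsilon_r]\!]$.
\item Two admissible families over $k[\![b]\!]$ and $k[\![b']\!]$ with the same sliced closed fiber are restrictions of one admissible family over $k[\![b,b']\!]$.
\item Additional slices on the closed fiber of a family over $k[\![b]\!]$ extend to the family.
\end{enumerate}
\end{lem}

\begin{proof}
Coherent sheaves on $\fX_m$ have no cohomology in degrees $\ge2$.
So for coherent $G$ on $\fX$, the groups $H^1(\fX_m,G)$ form a surjective system.
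It follows that $H^2(\fX,G)=0$, and that $H^1(\fX,G)$ surjects onto each of them.

We deform $\fX$ by regluing trivial deformations of its affine opens.
By formal smoothness the gluing automorphisms lift along square-zero extensions, and the obstruction to the cocycle condition lies in an $H^2$, which vanishes.
Each $D_j$ is an affine formal scheme.
So the obstructions to extending $D_j$ as a Cartier divisor, and then to extending $\varphi_j$, vanish as well.
The section $o$ extends because $\Pi$ is smooth.
Isolatedness and admissibility are unaffected.

This proves (3).
For (2), glue the two families over $k[\![b]\!]\times_kk[\![b']\!]$ and extend order by order.
For (1), choose $\xi_1,\dots,\xi_r\in H^1(\fX,T)$ whose images generate the finite $A$-module $H^1(\fX_\nu,T)$.
Extend the first-order deformation $\sum\epsilon_i\xi_i$ to all orders.
The result is regular by \eqref{eq:H1}.
\end{proof}

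\begin{lem} \label{lem:smoothable}
Every reduced proper curve over $k$ of embedding dimension at most three is smoothable.
\end{lem}

\begin{proof}
This is classical \cite{Schaps}; we recall why the characteristic plays no role.
A reduced curve has no local-to-global obstructions, so it suffices to smooth each singularity.
By the Hilbert--Burch theorem, the singularity is defined in a smooth threefold, with coordinates $x_1,x_2,x_3$, by the maximal minors of an $l\times(l+1)$ matrix $\Phi(x)$.
Perturbing $\Phi$ gives a flat deformation.
Consider $\Phi(x)+\Phi_0+\sum x_i\Phi_i$, with constant matrices $\Phi_i$.
At each point $x$, the map from the parameters to the $1$-jet of the matrix is an isomorphism.
A singular point occurs only if the rank is at most $l-2$, or if the rank is $l-1$ and the derivative does not surject onto the two-dimensional normal space of that stratum.
These conditions have codimensions $6$ and $4$.
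Both exceed $3$, so the general member is smooth.
\end{proof}

\begin{prop} \label{prop:transversality}
Consider a regular family, a point $\eta\in Z$, and a cycle $z=\sum m_iC_i$ over $\eta$.
Then $\dim\overline{\{\eta\}}\le\dim A+\kappa$.
If equality holds, then the $C_i$ are smooth and disjoint, and $(m_i-1)\,c_1\cdot C_i=0$ for all $i$.
\end{prop}

\begin{proof}
Let $C$ be the reduced union of the $C_i$.
Since $c_1\cdot C_i\ge0$, it suffices to prove that
\begin{equation} \label{eq:dimension}
\dim\overline{\{\eta\}}\le\dim A+c_1\cdot C,
\end{equation}
with strict inequality if $C$ is singular.

Let $S\subset\Hilb(\Gamma/R)$ be the closure of the point defined by $C$.
It is proper and generically finite over $\overline{\{\eta\}}$.
Choose a closed point $s\in S$, corresponding to a subscheme $C_s\subset\fX_b$.
Let $O$ be the quotient of $\widehat\cO_{S,s}$ by a minimal prime.
By excellence and the dimension formula, $\dim O=\dim\overline{\{\eta\}}$.
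Let $H$ be the complete local ring that pro-represents deformations of the pair $(b,\,C_s\subset\fX_b)$.
The family over $S$ gives a homomorphism $H\to O$.

We claim that it is finite.
Otherwise there is a nonconstant arc $\Spec k[\![t]\!]\to\Spec O$ along which both $b$ and the subscheme $C_s\subset\fX_b$ are constant.
After a finite extension, the arc lifts to the closure of the point $(C,(C_i)_i)$ in a product of Hilbert schemes.
On this closure the subschemes $C_i$ lie in $C$, and $w(\sum m_iC_i)=o_R$.
Along the arc, the cycle $\sum m_iC_i$ is supported on the constant curve $C_s$.
So it is constant, and so is the map to $\Pi$.
Hence the arc is constant in $\Spec R$, and then in $\Hilb(\Gamma/R)$, a contradiction.
Thus $\dim H/\mathfrak q=\dim\overline{\{\eta\}}$, where $\mathfrak q$ is the kernel of $H\to O$.

Next, the forgetful map from $\Spf H$ to the deformations of the abstract curve $C_s$ is formally smooth.
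Indeed, given a lift of the curve along a small extension, lift $b$ arbitrarily.
The obstruction to extending the embedding lies in $H^1(C_s,T|_{C_s})$.
Changing the lift of $b$ changes the obstruction by a Kodaira--Spencer class, so by regularity we can make it vanish.
The relative tangent space of the forgetful map has dimension
\[ d\coloneqq\dim A+\chi(T|_{C_s})=\dim A+c_1\cdot C+3\chi(\cO_C). \]

The stack of proper schemes of dimension at most one is algebraic and locally of finite type \cite[Chapter ``Moduli of Curves'']{Stacks}.
Choose a smooth chart $(V,v)$ at $C_s$, of relative dimension $r$.
Let $H'$ pro-represent the fiber product of $\Spf H$ and $\Spf\widehat\cO_{V,v}$ over this stack.
Then $H'$ is a power series ring in $r$ variables over $H$, and in $d$ variables over $\widehat\cO_{V,v}$.
Let $\xi\in V$ be the image of the prime $\mathfrak qH'$.
We obtain
\[ \dim H/\mathfrak q+r=\dim H'/\mathfrak qH'\le d+\dim\overline{\{\xi\}} . \]

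By uniqueness of algebraization, the curve at $\xi$ is geometrically isomorphic to $C$.
It is reduced, and it has embedding dimension at most three because $\Omega_{\Gamma/R}$ is a quotient of $T^\vee$.
The locus of smooth curves in $V$ has dimension $r-3\chi(\cO_C)$, and by Lemma \ref{lem:smoothable} its closure contains $\xi$.
Therefore $\dim\overline{\{\xi\}}\le r-3\chi(\cO_C)$, with strict inequality if $C$ is singular.
This proves \eqref{eq:dimension}.
\end{proof}

\section{Multiples of smooth curves} \label{sec:smooth}

We now compute, modulo $U$, the contribution of a cycle with smooth support.

\begin{defin}
Let $\tau=((g_i,\kappa_i,m_i))_i$ be a type of Chern number $\kappa$.
A \emph{family of type $\tau$} is an admissible family with the following properties.
The scheme $B\red$ is smooth, and $\fX\red$ is a disjoint union of smooth curves $C_i\to B\red$, with connected fibers of genus $g_i$ and $c_1\cdot C_i=\kappa_i$.
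The cycle $z\coloneqq\sum m_iC_i$ satisfies $z\cdot D_j=n_j$ and $w(z)=o$ over $B\red$.
\end{defin}

In such a family the objects with cycle $z$ are singled out by their degrees over the $C_i$.
They form an open and closed subset, so $\cl-_z$ is defined.

\begin{prop} \label{prop:smooth}
For every family of type $\tau$, we have $\cl-_z\in A^c_{Z_z}(R)\otimes U$.
\end{prop}

The proof needs a supply of such families.
Let $I=0$, and let $\fX/B$ and $z$ be as in the definition, but with no slices yet.
Let $D$ be a divisor meeting $\fX\red$ transversally in a section of one $C_i$.
Suppose that $D$ is identified with the completion along zero of a sum $\ell_1\oplus\ell_2$ of line bundles on $B$.
Use $D$ twice as a slice, with the projections to $\bbP(\cO\oplus\ell_1)$ and to $\bbP(\cO\oplus\ell_2)$.
We call this a \emph{standard pair} of slices.
We always take $n_j=z\cdot D_j$ and $o=w(z)$.
The condition $w(z')=o$ then says that $z'$ meets $D$ only at the origin.

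Embed the normal bundle $\cN$ of $\fX\red$ as a subbundle of a sum of line bundles of fiber degree at most $\delta$, for some $\delta\ge0$.

\begin{lem} \label{lem:standard}
If we use standard pairs along more than $m_i\delta$ disjoint sections of each $C_i$, the resulting family is isolated.
\end{lem}

\begin{proof}
Suppose not.
Then on a chart of some $\hM$, there is a prime which contains $I_R$ but is not open.
So there is a complete discrete valuation ring $O$, with uniformizer $\varpi$, and a point $\Spf O\to\hM$ with $w=o$, whose support is not contained in $\fX\red$.
Algebraize the support, and choose a component not contained in $\fX\red$.
After extending $O$, its normalization has a semistable model $C'$ mapping to the support.
We get a morphism $f$ from the completion of $C'$ to $\fX$, with $f^*\cI\cdot\cO_{C'}\ne0$.
The special fiber $f_0\colon C'_0\to C_i$ has degree between $1$ and $m_i$.

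Let $l\ge1$ be maximal with $f^*\cI\subset\varpi^l\cO_{C'}$.
Dividing by $\varpi^l$ gives a nonzero section $\sigma$ of $f_0^*\cN$.
It is constant on each connected subcurve contracted by $f_0$.
Since $C'_0$ is connected, $\sigma$ is nonzero on some component $C''$ which is not contracted.

Let $D$ be one of the slices, meeting $C_i$ at $x$.
By conservation of number, each connected component of $f_0^{-1}(x)$ contains the limit of a point of $f^{-1}(D)$ on the generic fiber.
Because $w=o$, the ideal $f^*\cI$ vanishes at that point.
So $\sigma$ vanishes on $f_0^{-1}(x)$.
Hence $\sigma|_{C''}$ has more than $m_i\delta$ zeros, which contradicts the choice of $\delta$.
\end{proof}

Let us apply this to a local curve $Y$ of type $\tau$ over $k$.
Use sufficiently many fibers of $Y\to\coprod C_i$ as standard pairs.
Let $B$ be an affine scheme which is a torsor under a vector bundle over $\bbP^r\times\bbP^r$ (Jouanolou's construction), with $r>c$.
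Then $A^c(B)$ is the space of forms of degree $c$ in $t_1,t_2$.
Twist $Y$ and its slices by the tautological $\mathbb G_m^2$-torsor on $B$, and complete along the zero section.
By Lemma \ref{lem:standard} we obtain a family of type $\tau$, which we call the \emph{test family}.
Its only cycle over $B$ is $z$.

\begin{lem} \label{lem:test}
For the test family, the image of $o^!\cl\sM$ in $A^c(B)$ is
\begin{equation} \label{eq:residue}
\mathrm e(t_1,t_2)\,\Res_\tau(\sM),
\end{equation}
where $\mathrm e$ is a nonzero multiple of a monomial, independent of $\sM$.
The same holds for the open and closed parts obtained by prescribing the class of each factor.
\end{lem}

\begin{proof}
By Lemma \ref{lem:functoriality}(3), the image is the equivariant integral of $o^![\sM(Y)]\vir$.
Lift the curves $C_i$, the line bundles and the chosen points to the Witt vectors of $k$.
The morphism $w$ is defined on the lift.
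A complete curve in a geometric fiber of the lift gives a section of the pullback of $\cN$.
Counting its zeros as above, we see that every cycle with $w=o$ is supported on the zero section.
So $\{w=o\}$ is proper over the Witt vectors.
By (V1), the integral can be computed in characteristic zero, and hence over $\C$.

There we apply the virtual localization formula \cite{GP} to the class $w^*[o]$.
All fixed points map to $o$, so we obtain \eqref{eq:residue}, with $\mathrm e$ the equivariant Euler class of the tangent space of $\Pi$ at $o$.
The weights of this tangent space are positive multiples of $t_1$ and of $t_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
We argue by induction on the size of $\tau$, for all fields $k$ at once.
By Lemmas \ref{lem:deformation}(1) and \ref{lem:functoriality}(1), it suffices to treat regular families.

Consider the counting problem $((M_{g_i},m_i))_i$.
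Let $\bH$ be the open and closed part of its stack on which the cycle of the $i$-th factor specializes to $C_i$, and let $\cl\bH$ be its class.
A stable map of genus $g_i$ and degree one to $C_i$ is an isomorphism.
So $\bH$ is a connected scheme, finite over $R$, which parametrizes deformations of the embedded curves $C_i$.
In a regular family these deformations are unobstructed, the point of $B$ being allowed to move.
Then $\bH$ is regular of the expected dimension $\dim A+\kappa$.
Its image $Z_\bH$ is thus an irreducible component of $Z_z$, and $\cl\bH$ is a positive multiple of $[Z_\bH]$.

Call $\rho\in\Q^\Lambda/U$ a \emph{weight} of a regular family of type $\tau$ if
\begin{equation} \label{eq:weight}
\cl-_z\equiv\cl\bH\otimes\rho\pmod{A^c_{Z_z}(R)\otimes U}.
\end{equation}
By Proposition \ref{prop:transversality}, the components of $Z_z$ of codimension $c$ form a basis of $A^c_{Z_z}(R)$.
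So there is at most one weight.
We must show that it exists and is zero.

\medskip
\paragraph{Step 1. The weight exists.}
Let $\eta$ be the generic point of a component of $Z_z$ of codimension $c$, other than $Z_\bH$.
Let $z'$ be a cycle over $\eta$ specializing to $z$.
By Proposition \ref{prop:transversality}, it has smooth support and defines a type $\tau'$.
Write $z'=\sum m_{ij}C_{ij}$, where $C_{ij}$ specializes to $d_{ij}C_i$.
Then $\sum_jm_{ij}d_{ij}=m_i$.
So the size of $\tau'$ is at most that of $\tau$, with equality only if $z'=\sum m_iC'_i$ and $C'_i$ specializes to the cycle $C_i$.

Suppose that equality holds.
The flat limit of $C'_i$ differs from $C_i$ at finitely many points, so the genus of $C'_i$ is at most $g_i$.
Its limit as a stable map has a component birational to $C_i$, so the genus is at least $g_i$.
Hence $(C'_i)_i$ is a point of $\bH$, contrary to the choice of $\eta$.

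Thus $\tau'$ has smaller size.
The completion of $\fX^\sharp$ along the support of $z'$ is a family of type $\tau'$, to which the induction hypothesis applies.
By Lemma \ref{lem:multiplicity}, the coefficient of $\eta$ in $\cl-_z$ lies in $U$.
This proves \eqref{eq:weight} for some $\rho$.

\medskip
\paragraph{Step 2. The weight is determined by any one closed fiber.}
The operations of Lemma \ref{lem:functoriality}(1) and (2) respect both $\cl-_z$ and $\cl\bH$.
So, between regular families, they preserve the weight.
In particular, the weight does not change when we complete the base at a closed point.

Now take two regular families over power series rings, whose closed fibers are the same formal threefold $\fX_0$ with the same cycle $z$.
By Lemma \ref{lem:deformation}(3), we can add to each family the slices of the other.
By Lemma \ref{lem:deformation}(2), both then become restrictions of one family, which is regular.
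Hence they have the same weight, which we denote by $\rho(\fX_0,z)$.
By Lemma \ref{lem:deformation}(1), all the closed fibers of any family of type $\tau$, regular or not, have the same weight.

\medskip
\paragraph{Step 3. Reduction to a local curve.}
Choose a line subbundle $L_1$ of the normal bundle $\cN$ of $C=\coprod C_i$ in $\fX_0$, with quotient $L_2$.
Cover $\fX_0$ by charts $\Spf\cO_C(V)[\![y_1,y_2]\!]$, with $V\subset C$ affine, in which $y_2$ generates $L_2^\vee\subset\cN^\vee$.
Conjugate the transition functions by
\[ (y_1,y_2)\longmapsto(\lambda^2y_1,\lambda^3y_2). \]
The linear part of the transition function for $y_2$ does not involve $y_1$.
So the new coefficients are polynomials in $\lambda$, and we get a formal threefold over $\Spec k[\lambda]$.
Its fiber at $1$ is $\fX_0$, and its fiber at $0$ is the completion of the total space of $L_1\oplus L_2$.
Fibers of the charts over points of $C$ provide standard pairs.
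By Lemma \ref{lem:standard}, we obtain a family of type $\tau$.

Choose a local curve $Y$ of type $\tau$ over $C$ whose normal bundle has determinant $\det\cN$.
A sufficiently negative line bundle $L_1$ is a subbundle of both normal bundles, with the same quotient $L_2$.
So $\fX_0$ and the completion $\widehat Y$ degenerate to the same formal threefold.
By Step 2, $\rho(\fX_0,z)=\rho(\widehat Y,z)$.

\medskip
\paragraph{Step 4. The weight of a local curve is zero.}
The closed fibers of the test family are isomorphic to $\widehat Y$.
So \eqref{eq:weight} holds with $\rho=\rho(\widehat Y,z)$ on a regular enlargement of the test family, and by restriction on the test family itself.
Apply $o^!$, push forward to $B$, and use Lemma \ref{lem:test}.
Over $\C$, the part corresponding to $\bH$ is the vector space $H^0(C,\cN)$, with obstruction space $H^1(C,\cN)$.
Its residue is $\prod_it_1^{-\chi(L_{i1})}t_2^{-\chi(L_{i2})}$.
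Dividing by $\mathrm e$ and setting $(t_1,t_2)=(1,-1)$, we find that $N_\tau\equiv\pm\rho$ modulo $U$.
Since $N_\tau\in U$, we conclude that $\rho=0$.
\end{proof}

\section{Curve counting on projective threefolds} \label{sec:main}

We can now prove the theorems of the introduction.
We begin with the statement for formal threefolds.

\begin{thm} \label{thm:formal}
For every admissible family, $\cl-\in A^c_Z(R)\otimes U$.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:deformation}(1) and \ref{lem:functoriality}(1), we may assume that the family is regular.
By Proposition \ref{prop:transversality}, the group $A^c_Z(R)$ has as a basis the finitely many components of $Z$ of codimension $c$.
Let $\eta$ be the generic point of one of them, and $z'$ a cycle over $\eta$.
By the same proposition, the completion of $\fX^\sharp$ along the support of $z'$ is a family of some type $\tau$.
Proposition \ref{prop:smooth} and Lemma \ref{lem:multiplicity} show that the coefficient of $\eta$ lies in $U$.
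\end{proof}

For the rest of this section, $X\subset\bbP(V)$ is a smooth projective threefold over $k$ with $-K_X$ nef, and $\beta$ is a nonzero class with $c_1\cdot\beta=\kappa$.

\begin{thm} \label{thm:Lefschetz}
The function $\sM\mapsto\cyc_*[\sM(X,\beta)]\vir$ lies in $A_\kappa(\Ch_\beta(X))\otimes U$.
In other words, it is a finite sum $\sum_\tau\gamma_\tau\otimes N_\tau$.
\end{thm}

\begin{proof}
Let $d$ be the degree of $\beta$.
Let $\Ch$ be the Chow variety of cycles of degree $d$ and Chern number $\kappa$.
It contains $\Ch_\beta(X)$ as an open and closed subset, so we may work with $\Ch$.
It is covered by the images of finitely many of the stacks $\sM(X)$.

A curve imposes at least $l+1$ conditions on hypersurfaces of degree $l$.
So for $l\gg0$, a general hypersurface section $D$ contains no curve of degree at most $d$.
Given two different cycles, a general $D$ avoids the points where distinct components of their supports meet, and so it cuts out different $0$-cycles on them.
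By noetherian induction on $\Ch\times\Ch$, finitely many such divisors $D_j$ separate all cycles.
Let $\varphi_j\colon D_j\to\bbP(V)$ be the inclusions, and let $\Pi_0$ be the corresponding product of projective spaces over $k$.
The image of the stacks $\sM(X)$ in $\Ch\times\Pi_0$ is closed.
It maps by universal homeomorphisms onto $\Ch$ and onto a closed subset $Z_0\subset\Pi_0$.
Hence $A_*(\Ch)=A_*(Z_0)$.

The next step is an algebraic form of Pardon's graph trick.
Let $B=\Spec A\to\Pi_0$ be a torsor under a vector bundle, with $A$ discrete, and let $o\colon B\to\Pi_0\times B$ be its graph.
The supports of the cycles with $w=o$ form a closed subset of $X\times B$, whose fibers over $B$ have dimension at most one.
Let $\fX$ be the completion of $X\times B$ along it, with the slices $D_j$.
The locus $\{w=o\}$ is the algebraic stack $\sM(X)\times_{\Pi_0}B$.
So this family is isolated, and it is admissible because $-K_X$ is nef.

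Apply $o^!$ to Theorem \ref{thm:formal}.
By Lemma \ref{lem:functoriality}(3), the class $o^!\cl\sM$ is the flat pullback of $w_*[\sM(X)]\vir$ to $o^{-1}(Z)=Z_0\times_{\Pi_0}B$.
Pullback to a torsor under a vector bundle is an isomorphism on Chow groups, and the theorem follows.
\end{proof}

\begin{thm} \label{thm:MNOP}
We have $Z_\PT(X,\beta)\in A_\kappa(\Ch_\beta(X))\otimes\Q(q)$, and
\[ (-q)^{-\kappa/2}Z_\PT(X,\beta)=(-iu)^\kappa Z_\GW(X,\beta)\qquad\text{under }-q=e^{iu}. \]
The same holds for the numerical series with any primary insertions from $H^*_{\text{\'et}}(X,\Q_\ell)$, where $\ell\ne p$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:Lefschetz}, we have $Z_\GW(X,\beta)=\sum\gamma_\tau Z_\GW(\tau)$ and $Z_\PT(X,\beta)=\sum\gamma_\tau Z_\PT(\tau)$, with the same finitely many $\gamma_\tau$.
Now apply Theorem \ref{thm:local_curves}(1).

For the last assertion, take a subvariety $S$ of a finite flat cover of some $\sM(X,\beta)$.
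Form the $r$-fold fiber power of the cycle over its generic point, take the closure in $S\times X^r$, and push forward to $X^r$.
The result depends only on the cycle $\cyc_*[S]$; in particular it is zero, for dimension reasons, if $S$ is contracted.
For stable maps this operation is given by the fiber powers of the universal curve, and for stable pairs by products of the classes $\mathrm{ch}_2(F)$.
So it respects rational equivalence.
Every subvariety of $\Ch_\beta(X)$ is the generically finite image of such an $S$, and so we obtain a homomorphism
\[ A_\kappa(\Ch_\beta(X))\longrightarrow A_{\kappa+r}(X^r). \]
In both theories, the series with insertions $\alpha_1,\dots,\alpha_r$ is obtained by applying it and pairing with $\alpha_1\otimes\dots\otimes\alpha_r$.
\end{proof}

\begin{thm} \label{thm:GV}
If $\kappa=0$, then $n_{g,\beta}\in\Z$ for all $g$, and $n_{g,\beta}=0$ for $g\gg0$.
\end{thm}

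\begin{proof}
Since $-K_X$ is nef, every effective summand of $\beta$ has Chern number zero, and we work with such classes only.
For a series $F(u,v)$ with $F(u,0)=1$, put
\[ \Log F\coloneqq\sum_{r\ge1}\frac{\mu(r)}r\log F(ru,v^r), \]
where $\mu$ is the M\"obius function.
Put $s\coloneqq2\sin(u/2)$.
By M\"obius inversion of \eqref{eq:GV}, the coefficient of $v^\beta$ in $\Log\big(1+\sum\deg Z_\GW(X,\beta')v^{\beta'}\big)$ is
\[ G_\beta\coloneqq\sum_gn_{g,\beta}\,s^{2g-2}=\sum_{r\mid\beta}\sum_g\frac{\mu(r)}r(ru)^{2g-2}N_{g,\beta/r}. \]
The number $N_{g,\beta/r}$ is the invariant in class $\beta$ of the counting problem $(M_g,r)$.
So Theorem \ref{thm:Lefschetz} gives $G_\beta=\sum_\tau\deg(\gamma_\tau)\,G_\tau$, where $G_\tau$ is the same expression formed with $N_\tau$.

If $\tau$ has several components, then $G_\tau=0$, because the source curves are connected.
For one component of genus $h$,
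\[ \sum_mG_{(h,0,m)}v^m=\Log\Big(1+\sum_mZ_\GW(h,0,m)v^m\Big). \]
By Theorem \ref{thm:local_curves}(2), this equals $s^{-2}v$ if $h=0$.
If $h\ge1$, its coefficients lie in $\Q[\cos u]=\Q[s^2]$.
Hence $G_\beta\in s^{-2}\Q[s^2]$, which is the vanishing statement.

Put $y\coloneqq-q=e^{iu}$, so that $s^2=2-y-y^{-1}$, and $u\mapsto ru$ becomes $y\mapsto y^r$.
By Theorem \ref{thm:MNOP}, the expansion of $G_\beta$ at $y=0$ is the coefficient of $v^\beta$ in $\Log\big(1+\sum\deg Z_\PT(X,\beta')v^{\beta'}\big)$.
Stable pair invariants are integers, since $P_n(X,\beta')$ is an algebraic space.
So the series inside $\Log$ is a product $\prod(1-y^lv^{\beta'})^{-a_{l,\beta'}}$ with integer exponents, and
\[ \sum_gn_{g,\beta}\,s^{2g-2}=\sum_la_{l,\beta}\,y^l\in\Z(\!(y)\!). \]
The sum on the left is finite, and $s^{2g-2}$ lies in $\pm y^{1-g}(1+y\Z[\![y]\!])$.
Descending induction on $g$ gives $n_{g,\beta}\in\Z$.
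\end{proof}

\section{Appendix: projective covers of the moduli spaces}

We record two facts that were used to push virtual classes forward.
The first adapts an argument of Kresch and Vistoli \cite{KV} to non-reduced stabilizers.
Let $W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$.

\begin{lem} \label{lem:cover}
The stack $M$ of stable maps of given genus and degree to $\bbP^N_W$ is the quotient of a quasi-projective scheme by a linearized action.
It has a finite flat cover by a projective $W$-scheme.
\end{lem}

Both properties pass to base changes and closed substacks, and so to all the proper stacks of stable maps in this paper.

\begin{proof}
The first assertion is proved in \cite{AO}, together with the projectivity of the coarse space.
So $M$ has a vector bundle $\mathcal V$, of rank $n$ say, whose frame bundle is an algebraic space.
The frame bundle is a fiberwise dense open subset of $\bbP(\mathcal V^{\oplus n}\oplus\cO)$.
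Let $Q$ be the $r$-fold fiber power of this projective bundle, with $r>\dim M$, and let $e$ be its relative dimension.
Then $Q$ is an algebraic space outside a closed substack $\Sigma$ of fiberwise codimension at least $r$.
In particular $\dim\Sigma<e$.

Some power of any line bundle on $Q$ descends to the coarse space.
Indeed, \'etale locally on the coarse space, $Q$ has a finite flat cover by a scheme on which the bundle is trivial, and we can take norms.
Applying this to a line bundle ample over $M$, we see that the coarse space of $Q$ is projective.

On its special fiber, choose successively $e$ general hypersurfaces of large degree.
The components of the geometric fibers over $M$ of each partial intersection form a bounded family of varieties of positive dimension.
So the next hypersurface can be chosen to contain none of them, and to lower the dimension of the intersection with $\Sigma$.
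Lift the hypersurfaces to $W$, and let $M'\subset Q$ be the preimage of their intersection.
By properness, $M'$ misses $\Sigma$ and has finite nonempty fibers over $M$.
It is a relative complete intersection in the smooth $M$-stack $Q$, so it is flat over $M$.
It is an algebraic space, finite over the coarse space of $Q$, so it is a projective scheme.
\end{proof}

\begin{lem} \label{lem:projective}
Let $\pi\colon\Gamma\to\Spec R$ be projective with fibers of dimension at most one.
In each degree, $P_n(\Gamma/R)$ is a projective $R$-scheme.
\end{lem}

\begin{proof}
On a geometric fiber, let $\omega$ be the dualizing sheaf in dimension one, and put $F^D\coloneqq\cHom(F,\omega)$.
Choose $l$ such that, for all stable pairs of the given degree, $H^0(F(-l))=0$ and $F^D(l)$ is globally generated.
The formation of $R^1\pi_*$ commutes with base change.
So $R^1\pi_*F(-l)$ is a locally free quotient of the pullback of $R^1\pi_*\cO_\Gamma(-l)$, and we get a morphism to a Grassmannian.
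At a geometric point, the dual of this quotient is $H^0(F^D(l))\subset H^0(\omega(l))$.
It determines the subsheaf $F^D\subset\omega$, and hence the pair, by biduality.
The morphism to the Grassmannian is thus proper and injective on geometric points, so it is finite.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} D.~Abramovich and F.~Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001); arXiv:math/9808074.

\bibitem{BF} K.~Behrend and B.~Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).

\bibitem{BP} J.~Bryan and R.~Pandharipande, \emph{The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).

\bibitem{BCCO} D.~Burek, T.~Chmiel, S.~Cynk and M.~Oczko, \emph{A projective Calabi--Yau threefold in characteristic 5 non-liftable to characteristic 0}, arXiv:2611.15943.

\bibitem{CvS} S.~Cynk and D.~van Straten, \emph{Small resolutions and non-liftable Calabi--Yau threefolds}, Manuscripta Math. 130 (2009).

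\bibitem{DIW} A.~Doan, E.-N.~Ionel and T.~Walpuski, \emph{The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem{EG} D.~Edidin and W.~Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).

\bibitem{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{GR} D.~Gaitsgory and N.~Rozenblyum, \emph{DG indschemes}, Contemp. Math. 610 (2014).

\bibitem{GV} R.~Gopakumar and C.~Vafa, \emph{M-theory and topological strings II}, arXiv:hep-th/9812127.

\bibitem{GP} T.~Graber and R.~Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique I, III}, Publ. Math. IH\'ES 4 (1960), 11 (1961).

\bibitem{HLP} D.~Halpern-Leistner and A.~Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. 159 (2023).

\bibitem{Hirokado} M.~Hirokado, \emph{A non-liftable Calabi--Yau threefold in characteristic 3}, Tohoku Math. J. 51 (1999).

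\bibitem{HT} D.~Huybrechts and R.~Thomas, \emph{Deformation-obstruction theory for complexes via Atiyah and Kodaira--Spencer classes}, Math. Ann. 346 (2010).

\bibitem{IP} E.-N.~Ionel and T.~Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

\bibitem{KM} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976).

\bibitem{Kollar} J.~Koll\'ar, \emph{Families of varieties of general type}, Cambridge University Press, 2023.

\bibitem{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem{Manolache} C.~Manolache, \emph{Virtual pull-backs}, J. Algebraic Geom. 21 (2012).

\bibitem{MNOP} D.~Maulik, N.~Nekrasov, A.~Okounkov and R.~Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory I, II}, Compos. Math. 142 (2006).

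\bibitem{MOOP} D.~Maulik, A.~Oblomkov, A.~Okounkov and R.~Pandharipande, \emph{Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds}, Invent. Math. 186 (2011).

\bibitem{MPT} D.~Maulik, R.~Pandharipande and R.~Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem{Monavari} S.~Monavari, \emph{Double nested Hilbert schemes and the local stable pairs theory of curves}, Compos. Math. 158 (2022).

\bibitem{OP} A.~Okounkov and R.~Pandharipande, \emph{The local Donaldson--Thomas theory of curves}, Geom. Topol. 14 (2010).

\bibitem{Olsson} M.~Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005).

\bibitem{PP} R.~Pandharipande and A.~Pixton, \emph{Gromov--Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. 30 (2017).

\bibitem{PT} R.~Pandharipande and R.~Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).

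\bibitem{Pardon} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem{Poma} F.~Poma, \emph{Gromov--Witten theory of schemes in mixed characteristic}, arXiv:1110.6395.

\bibitem{PY} M.~Porta and T.~Y.~Yu, \emph{Derived Hom spaces in rigid analytic geometry}, arXiv preprint, January 2018.

\bibitem{PYGW} M.~Porta and T.~Y.~Yu, \emph{Non-archimedean Gromov--Witten invariants}, arXiv:2209.13176.

\bibitem{Schaps} M.~Schaps, \emph{Deformations of Cohen--Macaulay schemes of codimension 2 and non-singular deformations of space curves}, Amer. J. Math. 99 (1977).

\bibitem{Schroer} S.~Schr\"oer, \emph{Some Calabi--Yau threefolds with obstructed deformations over the Witt vectors}, Compos. Math. 140 (2004).

\bibitem{Siebert} B.~Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.

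\bibitem{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\end{thebibliography}

\end{document}
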